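\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\numberwithin{equation}{section}
\def\div{\mathop{\mathrm{div}}}
\def\Re{\mathop{\mathrm{Re}}}
\def\Im{\mathop{\mathrm{Im}}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\s}{\mathsf}

\begin{document}

\title{\bfseries\Large Unique continuation for $p$-Laplace equations:\\ measurable coefficients in the plane\\ and a counterexample in higher dimensions}
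\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove strong unique continuation in the plane, for all $p>1$, for quasilinear equations of
$p$-Laplace type with measurable principal part and unbounded lower-order coefficients. We then show
that the restriction to the plane is necessary: if $N\geq3$ and $p\neq2$ is close to $2$, there is a
smooth bounded potential $V$ such that
\[
-\Delta_pu=V|u|^{p-2}u\qquad\mbox{in }\R^N
\]
has a nontrivial solution vanishing on a half-space.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: two mechanisms and main results}

In this paper we ask how far unique continuation extends for equations modelled on
\begin{equation}\label{eq:model}
-\Delta_pu=f\quad\mbox{in }\Omega\subset\R^N,\qquad |f|\leq C\big(|u|^{p-1}+|\nabla u|^{p-1}\big).
\end{equation}
Mercuri has shown, in \cite{M1} for $1<p<2$ and $f=f(u)$, and in \cite[Theorem A]{M2} in general, that
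for $N=2$ a nontrivial $C^{1,\alpha}$ solution has only zeros of finite order. He deduces weak unique
continuation for axially symmetric solutions when $N\geq3$. His proof differentiates the stress field, so
it needs a regular principal part, and it is two-dimensional. The problem for $N\geq3$ without symmetry
is left open in \cite[Related question 1)]{M1}.

We show that the regularity can be dispensed with, and that the restriction on the dimension cannot.

\subsection*{Unique continuation in the plane with measurable coefficients}

Let $u\in W^{1,p}_\loc(\Omega)$, and let $F$ and $f$ be measurable, with $-\div F=f$ in the sense of
distributions and, almost everywhere,
\begin{equation}\label{eq:structure}
\begin{gathered}
F\cdot\nabla u\geq|\nabla u|^p-|bu|^p,\qquad |F|\leq C_0|\nabla u|^{p-1}+|bu|^{p-1},\\
|f|\leq b|\nabla u|^{p-1}+b^p|u|^{p-1}.
\end{gathered}
\end{equation}
These are the structure conditions of Serrin \cite{Se}. No continuity, monotonicity or homogeneity of
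$F=\mathcal A(x,u,\nabla u)$ is assumed.

\begin{thmletter}[Unique continuation in the plane]\label{thm:plane}
Let $p>1$, let $\Omega\subset\R^2$ be a domain, and let $u\not\equiv0$ be as above, with
$0\leq b\in L^q_\loc(\Omega)$ for some $q>2$, $q\geq p$.
\begin{enumerate}
\item[(i)] The set $\{u=0\}$ has measure zero.
\item[(ii)] For each $x_0\in\Omega$ there is $m>0$ such that
$\int_{B_\rho(x_0)}|u|^p\geq\rho^m$ for all small $\rho>0$.
\item[(iii)] If $b=0$, $\Omega$ is simply connected and $u$ is not constant, then $u=h\circ\chi$, where
$\chi$ is a homeomorphism onto a planar domain and $h$ is harmonic.
\end{enumerate}
\end{thmletter}

The case $F=|\nabla u|^{p-2}\nabla u$, $b\in L^\infty_\loc$ contains \cite[Theorem A(i)--(ii)]{M2}. The
assertion of \cite{M2} on critical points has no meaning at the present regularity; (iii) is a
topological substitute when $b=0$. For $p\leq2$ the threshold $2$ cannot be lowered, as
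$u=\exp(-|x|^{-\gamma})$, $b=C|x|^{-1-\gamma}$ shows; we do not treat $q=2$. For $p>2$ all potentials in
$L^1_\loc$ and all drifts in $L^p_\loc$ are allowed.

For linear equations, strong unique continuation in this generality is due to Alessandrini \cite{Al}.
For $p\neq2$ the closest results, besides \cite{M1,M2}, are those of Manfredi \cite{Man} for
$p$-harmonic functions, and of Alessandrini and Sigalotti \cite{AS} and Guo and Kar \cite{GK} for
Lipschitz coefficients.

The proof uses a conjugate function $v$, as in Aronsson and Lindqvist \cite{AL}, and logarithmic
estimates inspired by the theory of mappings of finite distortion \cite{MV,KO}. For $p\neq2$ the map
$(u,v)$ is not quasiregular in general. The new observation is that $(u,K^{2-p}v)$ satisfies a logarithmic
estimate down to the level $e^{-K}$, uniformly as $K\to\infty$.

\subsection*{Failure of unique continuation in higher dimensions}

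\begin{thmletter}[A solution vanishing on a half-space]\label{thm:space}
There is $\eps_0>0$ with the following property. If $0<|p-2|<\eps_0$ and $N\geq3$, there are
$V\in C^\infty(\R^N)$, bounded together with each of its derivatives, and a weak solution
$u\in C^{1,\alpha}_\loc(\R^N)$ of
\[
-\Delta_pu=V|u|^{p-2}u\qquad\mbox{in }\R^N ,
\]
such that $u\not\equiv0$ and $u=0$ on $\{x_N\geq0\}$. Moreover, $|V|\leq C|u|^\gamma$ for some $\gamma>0$.
\end{thmletter}

Thus the symmetry assumption in \cite[Theorem B]{M2} cannot be removed, and the classical unique
continuation theorem for $-\Delta-V$ is unstable with respect to $p$. We do not settle the other values of
$p\neq2$, nor the case $V=0$, for which see \cite{GM,Z}.

As in the linear examples of Pli\'s \cite{Pl} and Miller \cite{Mi}, our solution passes through waves of
increasing frequency. In those examples, and in the quasilinear one of Martio \cite{Mar}, the failure is
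caused by a variable principal part. Here the frequency is raised by the $p$-Laplacian itself. In
Section \ref{sec:amplitude} we derive a system of ordinary differential equations for the interaction
of harmonic waves, to first order in $p-2$, and find a heteroclinic chain joining two single waves of
different frequencies. In Section \ref{sec:hetero} we lift it to exact $p$-harmonic functions. The
potential only serves to glue rescaled copies of these, in Section \ref{sec:glue}. Heteroclinic chains in
invariant subspaces are familiar from \cite{GH}, and were used to transfer energy to high frequencies in
the nonlinear Schr\"odinger equation in \cite{CKSTT}.

\section{A conjugate function for the stress field}

In this section and the next we work under the assumptions of Theorem \ref{thm:plane}. We may take
$q<\infty$, and $q=p$ if $p>2$. By \cite{Se}, $u$ is continuous and, on small concentric discs,
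\begin{equation}\label{eq:serrin}
\sup_{B_\rho}|u|^p+\rho^{p-2}\int_{B_\rho}|\nabla u|^p\leq C\rho^{-2}\int_{B_{2\rho}}|u|^p .
\end{equation}
We first correct $F$ to a divergence-free field with the same structure. We write $p'=p/(p-1)$.

\begin{lemma}[The conjugate function]\label{lem:conj}
Each point of $\Omega$ is the centre of a disc $D$ on which there are $v\in W^{1,p'}(D)$ and
$0\leq e\in L^q(D)$ with
\begin{equation}\label{eq:conj}
\det(\nabla u,\nabla v)\geq\tfrac12|\nabla u|^p-|eu|^p,\qquad |\nabla v|\leq C|\nabla u|^{p-1}+|eu|^{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $|D|\leq1$ and $\frac1r=1-\frac{p-1}q$, so that $1<r\leq p$. For $\varphi\in C_c^\infty(D)$ put
$y=|u|^{p-1}|\varphi|$, $Y=|\nabla u|^{p-1}|\varphi|$ and
\[
I=\int|F||\nabla\varphi|,\qquad J=\big\||u|^{p-1}\nabla\varphi\big\|_r,\qquad R=\int(bY+b^py).
\]
We claim that $R\leq\delta(I+J+R)$, where $\delta$ tends to zero with the radius of $D$. We normalise
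$I+J+R=1$ and use truncations, as in \cite{BG}. Testing the equation with
$\mathrm{sgn}(u)|\varphi|\min\{y,\tau\}^{p'-1}$ gives the first of the inequalities
\begin{equation}\label{eq:trunc}
\int_{\{y<\tau\}}Y^{p'}\leq C\tau^{p'-1},\qquad
|\nabla y|\leq Cy^{2-p'}Y^{p'-1}+|u|^{p-1}|\nabla\varphi|\quad\mbox{on }\{y>0\};
\end{equation}
the second is the chain rule.

If $p>2$, then $r=p$. With $\tau=2\max y$, Morrey's inequality gives $\tau\leq C\tau^{1/p'}+C$. Hence
$\|y\|_\infty+\|Y\|_{p'}\leq C$.

If $p\leq2$, let $\frac1{r^*}=\frac1r-\frac12>0$ and $\mu(\tau)=|\{y>\tau\}|$. Sobolev's inequality for
$\min\{(y-\tau)_+,\tau\}$ and H\"older's inequality give
\[
\tau\mu(2\tau)^{1/r^*}\leq C\big(\tau\mu(\tau)^{1-p/q}\big)^{1/p'}+C .
\]
Since $q>2$, we have $\frac1{r^*}<1-\frac pq$. So the finite number $S=\sup_\tau\tau\mu(\tau)^{1/r^*}$
satisfies $S\leq CS^{1/p'}+C$, and $\mu(\tau)\leq C\tau^{-r^*}$. Optimising in $\tau$ the bound
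$|\{Y>\lambda\}|\leq C\tau^{p'-1}\lambda^{-p'}+\mu(\tau)$, we get $|\{Y>\lambda\}|\leq C\lambda^{-s}$ with
$\frac1s=\frac1{p'}+\frac1{pr^*}<1-\frac1q$.

In both cases $\|y\|_{(q/p)'}+\|Y\|_{q'}\leq C$, and the claim follows from H\"older's inequality.

Thus $|\int f\varphi|\leq2\delta(I+J)$ on a small disc. By the Hahn--Banach theorem in $L^1\times L^r$,
we have $f=-\div E$, where $|E|\leq2\delta|F|+|e_0u|^{p-1}$ and $e_0\in L^q(D)$. Write
$F-E=(\partial_2v,-\partial_1v)$. Then $\det(\nabla u,\nabla v)=(F-E)\cdot\nabla u$, and \eqref{eq:conj}
follows from \eqref{eq:structure} and Young's inequality when $\delta$ is small.
\end{proof}

\section{Unique continuation in the plane}

Let $D$ be as in Lemma \ref{lem:conj}, centred at $0$. For $w\in W^{1,p'}$ and $0<h_1<h_2$ set
\[
H=|u|^p+|w|^{p'},\qquad \Theta=\frac1H\Big(\frac{u\,dw}p-\frac{w\,du}{p'}\Big),\qquad
g=\log\frac{\min\{\max\{H,h_1\},h_2\}}{h_1},
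\]
and $U=\{h_1<H<h_2\}$. In the $(u,w)$-plane, $d\Theta=0$ and $dH\wedge\Theta=du\wedge dw$. Hence, by
approximation of $u$, $w$ and of the truncation,
\begin{equation}\label{eq:stokes}
d(g\Theta)=\mathbf 1_U\frac{du\wedge dw}H,\qquad\mbox{while}\qquad
|\Theta|+|\nabla\log H|\leq C\Big(\frac{|\nabla u|}{H^{1/p}}+\frac{|\nabla w|}{H^{1/p'}}\Big).
\end{equation}
On almost every circle about $0$, a fixed sequence of smooth approximations of $(u,v)$ converges in
$W^{1,p}\times W^{1,p'}$. We use only such circles, for which Stokes' formula is available.

\begin{lemma}[Omitted values]\label{lem:omit}
If $u\not\equiv0$ in $D$ and $c\in\R$, then $(u,v)$ omits the value $(0,c)$ on almost every circle about
$0$ in $D$.
\end{lemma}

\begin{proof}
For $K\geq1$ take $w=K^{2-p}(v-c)$, $h_1=\exp(-K)$, $h_2=1$, and put
$X=\mathbf 1_U|\nabla u|/(KH^{1/p})$. On $U$, by \eqref{eq:conj},
\[
\frac{\det(\nabla u,\nabla w)}H\geq K^2\big(\tfrac12X^p-e^p\big),\qquad
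|\Theta|+|\nabla g|\leq CK\big(X+X^{p-1}+e^{p-1}\big).
\]
On $\{H\geq1\}$ we have $|\Theta|\leq CK(|\nabla u|+|\nabla v|)$, and $0\leq g\leq K$ everywhere. Test
\eqref{eq:stokes} with $\zeta^s$, where $0\leq\zeta\in C^\infty_c(D)$ and $s=\max\{p,p'\}$, and divide by
$K^2$:
\[
\int\zeta^sX^p\leq C+C\int\zeta^{s-1}\big(X+X^{p-1}\big),
\]
with $C$ independent of $K$. By Young's inequality $X$ is bounded in $L^p_\loc$, so $g/K$ is bounded in
$W^{1,s'}_\loc(D)$. As $K\to\infty$, $g/K$ converges pointwise to the indicator of $\{(u,v)\neq(0,c)\}$,
because $\log H=O(\log K)$ at each point of this set. The indicator is therefore a Sobolev function, and
equals $1$ almost everywhere. By Fatou's lemma, on almost every circle a subsequence of $g/K$ is bounded
in $W^{1,s'}$, hence equicontinuous. There the indicator is continuous, so it equals $1$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
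If $u$ vanishes on a disc contained in $D$, then $v$ is constant there, and $u\equiv0$ in $D$ by
Lemma \ref{lem:omit}. By connectedness, $u$ vanishes on no open set.

(ii) Suppose the assertion fails at $x_0=0$. By \eqref{eq:serrin}, \eqref{eq:conj} and Fubini's theorem,
there are radii $\rho_j\to0$ and constants $c_j$ such that, with $w=|x|^{p-2}(v-c_j)$,
\[
H\leq\exp(-T_j)\quad\mbox{on }\partial B_{\rho_j},\qquad \ell_j:=\log(1/\rho_j)=o(T_j).
\]
Along a subsequence $c_j$ converges in $[-\infty,\infty]$. By Lemma \ref{lem:omit} there is a fixed circle
$\partial B_R$ on which $H\geq h_2>0$ and $\int|\Theta|\leq C$ for all large $j$. We drop the index $j$ and
take $h_1=\exp(-T)$. Then $g=0$ on $\partial B_\rho$ and $g=T+\log h_2$ on $\partial B_R$.

Give $B_R\setminus B_\rho$ the measure $d\nu=|x|^{-2}dx$, of mass $O(\ell)$, and put
$X=\mathbf 1_U|x||\nabla u|/H^{1/p}$ and $\tilde e=|x|e$. Since $q>2$ and $q\geq p$, we have
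$\int\tilde e^pd\nu\leq C$. On $U$,
\[
|x|^2\frac{\det(\nabla u,\nabla w)}H\geq\tfrac12X^p-\tilde e^p-CX,\qquad
|x||\nabla g|\leq C\big(X+X^{p-1}+\tilde e^{p-1}+1\big).
\]
Stokes' formula gives $\int X^pd\nu\leq CT$. Integrating $\nabla g$ along rays, we reach the contradiction
\[
T+\log h_2\leq\int|x||\nabla g|\,d\nu\leq C\big(T^{1/p}\ell^{1/p'}+T^{1/p'}\ell^{1/p}\big)=o(T).
\]

(i) We argue as in \cite{dFG}. At a density point of $\{u=0\}$, \eqref{eq:serrin} gives
$\sup_{B_\rho}|u|=o(1)\sup_{B_{2\rho}}|u|$ as $\rho\to0$, contrary to (ii).

(iii) Now $v$ exists on $\Omega$, with $e=0$. It satisfies \eqref{eq:structure} with exponent $p'$ and a
multiple of the field $(-\partial_2u,\partial_1u)$, so it is continuous. By Lemma \ref{lem:omit}, applied
to $u-u(x_0)$, each $x_0$ is surrounded by small circles on which $\Psi=(u,v)$ omits $\Psi(x_0)$. Thus
$\Psi$ is light. If $G\subset\subset\Omega$ and $y\in\Psi(G)\setminus\Psi(\partial G)$, then
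$\deg(\Psi,G,y)=\int_G\phi(\Psi)\det D\Psi>0$, where $\phi$ is a narrow mollifier at $y$; indeed $u$ is
nowhere locally constant. A light map with this property is open and discrete \cite{TY}. By Stoilow's
theorem it is a holomorphic function of a homeomorphism.
\end{proof}

\section{An amplitude system for interacting harmonic waves}\label{sec:amplitude}

From now on $\eps=p-2$, and points of $\R^3$ are written $(x,t)$ with $x\in\R^2$. Away from critical
points, the $p$-Laplace equation reads
\[
\Delta u=-\eps\,\cN(u),\qquad \cN(u)=\nabla u\cdot\nabla\log|\nabla u|,\qquad |\cN(u)|\leq|D^2u| .
\]
Given unit vectors $\omega_1,\dots,\omega_n\in\R^2$, consider the harmonic functions
\[
H_{a,\theta}(x,t)=e^{-t}\sum_ja_j\cos(\omega_j\cdot x+\theta_j).
\]
With $z_j=a_je^{i\theta_j}$, we have $Y=(Y',Y_3):=-\nabla H_{a,\theta}(0)=\sum_j(\omega_j\Im z_j,\Re z_j)$.
Let $\E$ denote the mean over independent uniform phases $\theta_j$. Let $\E_j$ be the same mean, except
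that $z_j$ is uniform in the \emph{disc} of radius $|a_j|$. Set
\[
\kappa_\omega(Y)=\frac{Y_3^2-(\omega\cdot Y')^2}{|Y|^2},\qquad G_j(a)=\E_j\,\kappa_{\omega_j}(Y).
\]
Then
\begin{equation}\label{eq:average}
2\,\E\big[\cos\theta_j\;\cN(H_{a,\theta})(x,t)\big]=a_j\big(1+G_j(a)\big)e^{-t}\cos(\omega_j\cdot x).
\end{equation}
By translation and evenness in $\theta$, it suffices to check this at the origin. There
$\cN=Y_3-Y'\cdot\sum_i\omega_i\partial_{\theta_i}\log|Y|$, and integration by parts turns the left side into
\[
a_j+2\,\E\big[(Y_3\cos\theta_j-\omega_j\cdot Y'\sin\theta_j)\log|Y|\big].
\]
In the $z_j$-plane the field $(Y_3,-\omega_j\cdot Y')\log|Y|$ has divergence $\kappa_{\omega_j}(Y)$, so
the divergence theorem gives \eqref{eq:average}.

Given real numbers $\sigma_j$, the \emph{amplitude system} is
\begin{equation}\label{eq:ode}
\dot a_j=X_j(a):=a_j\big(1+\sigma_j+G_j(a)\big).
\end{equation}
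It is homogeneous, so it induces a flow on the unit sphere, in a time variable $\tau$. For each set $S$
of indices, the \emph{face} $\{a_j=0\mbox{ for }j\notin S\}$ is invariant.

\begin{prop}[A heteroclinic chain]\label{prop:chain}
There are directions $\omega_j$ in an open quadrant, numbers $\sigma_j$, faces $S_1,S_2,S_3$ and
equilibria $P_0,\dots,P_3$ with the following properties, where $S_0=S_4=\emptyset$.
\begin{enumerate}
\item[(i)] $P_0$ and $P_3$ are coordinate vectors, whose indices $\s I$ and $\s F$ satisfy
$\sigma_{\s F}<\sigma_{\s I}$.
\item[(ii)] $P_i$ is hyperbolic in the face $S_i\cup S_{i+1}$.
\item[(iii)] In the face $S_i$ there is an orbit from $P_{i-1}$ to $P_i$, along which the unstable and
stable manifolds in that face meet transversally.
\end{enumerate}
The field $X$ is $C^1$ in $(a,\omega)$ near the closures of these orbits. In particular (i)--(iii) persist
under small changes of the $\omega_j$.
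\end{prop}

\begin{proof}
We use three single modes $\s I,\s O,\s F$ and four \emph{clusters} $\s A,\s B,\s C,\s D$, each made of $J$
modes with the same $\omega$ and $\sigma$. We take $\omega=(\cos\delta\alpha,\sin\delta\alpha)$ and
$\sigma=\delta^2(s-\alpha^2/2)$, where
\[
\begin{array}{c|ccccccc}
 &\s I&\s A&\s O&\s B&\s C&\s D&\s F\\\hline
\alpha&-1&-1&0&m&1.4&0.9&0.9\\
s&0.95&0.96&0&1&1.01&0.82&0.83
\end{array}
\]
We choose $m$ large, then $\delta$ small, then $J$ large; a final rotation puts the directions in a
quadrant. Note that $\sigma_{\s F}=0.425\,\delta^2<0.45\,\delta^2=\sigma_{\s I}$. Until Step 5 we work on
the invariant set of \emph{symmetric} states, in which every mode of a cluster $\nu$ has amplitude
$a_\nu/\sqrt J\geq0$.

\emph{Step 1: the limit $J\to\infty$.} By the local central limit theorem, the density of
$J^{-1/2}\sum_{j\leq J}e^{i\theta_j}$ converges to a Gaussian, with each of its derivatives, uniformly and in
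$L^1$. (The theorem applies because the characteristic function of $e^{i\theta}$ decays like
$|\xi|^{-1/2}$.) Hence $\E|Y|^{-3/2}$ is locally bounded, uniformly in $J$, wherever some cluster is
present. The same holds for slightly perturbed amplitudes and directions. Since
$|\nabla\kappa_\omega|\leq C/|Y|$, we may differentiate under the mean, with uniformly integrable
derivatives. So the $G_j$ are $C^1$ in $(a,\omega)$ there. On symmetric states they converge in $C^1_\loc$ to
the functions obtained by replacing each cluster with a circular complex Gaussian $z_\nu$ of variance
$a_\nu^2$. For a member of a cluster, or for a mode of zero amplitude, the limit is
$\E\,\kappa_{\omega_j}(Y)$. Near the vertices $\s I$ and $\s F$ the $G_j$ are smooth, as $Y\neq0$.

\emph{Step 2: the limit $\delta\to0$.} In the Gaussian system let $a_{\s I}=a_{\s F}=0$, and put
\[
r=\frac{a_{\s O}^2}{\sum a_\nu^2},\qquad \mu_l=\frac{\sum\alpha_\nu^la_\nu^2}{\sum a_\nu^2},\qquad
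\zeta=\sum z_\nu,\qquad Z=z_{\s O}+\zeta,\qquad Z_l=\sum\alpha_\nu^lz_\nu ,
\]
with sums over the clusters. We claim that, for $\omega=(\cos\delta\alpha,\sin\delta\alpha)$,
\begin{equation}\label{eq:small}
\delta^{-2}\,\E\,\kappa_\omega(Y)\to\tfrac12\alpha^2-e^{-r}\mu_1\alpha+\tfrac14e^{-r}\big(\mu_2+(1-r)\mu_1^2\big)
\end{equation}
in $C^1_\loc$ on $\{r<\infty\}$. We have
$\varrho e^{i\phi}:=Y_3+iY_1=Z-\frac i2\delta^2\Im Z_2+O(\delta^4)$, $Y_2=\delta\Im Z_1+O(\delta^3)$, and
\[
\kappa_\omega(Y)=\cos2\phi-\frac{Y_2^2\cos2\phi}{\varrho^2+Y_2^2}
+\frac{(Y_1^2-Y_2^2)\sin^2\delta\alpha-Y_1Y_2\sin2\delta\alpha}{\varrho^2+Y_2^2}.
\]
Given $z_{\s O}$, the pair $(Y_3,Y_1)$ has a nondegenerate Gaussian density, smooth in $(a,\delta^2)$, and
$Y_2/\delta$ is an affine function of $Y_1$ plus an independent Gaussian. So the mean of the first term is
smooth in $(a,\delta^2)$. From the second we subtract, for $\varrho<1$, the same expression with $Y_2$ and
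the density frozen at $\varrho=0$; this has zero angular mean. After that, the last two terms divided by
$\delta^2$, and their $a$-derivatives, are $O(1/\varrho)$ near $\varrho=0$, and dominated convergence
applies. Averaging over a common rotation of $Z,Z_1,Z_2$, we find the limit
\[
\tfrac14\,\E\Re\frac{Z_2}Z+\tfrac14\,\mathrm{p.v.}\,\E\Re\frac{Z_1^2}{Z^2}+\tfrac12\alpha^2-\alpha\,\E\Re\frac{Z_1}Z .
\]
Now $Z_l-\mu_l\zeta$ is a circular Gaussian independent of $\zeta$. Given $z_{\s O}=w$, the mean of $1/Z$
is $(1-e^{-r})/w$. This formula and its $\partial_w$-derivative give $\E(\zeta/Z)=e^{-r}$ and
$\mathrm{p.v.}\,\E(\zeta/Z)^2=(1-r)e^{-r}$, which proves \eqref{eq:small}.

The limit of $\delta^{-2}G_{\s O}$ is the mean over $[0,r]$ of \eqref{eq:small} with $\alpha=0$. After
rescaling time by $\delta^2$, the limit system is therefore
\begin{equation}\label{eq:limit}
\frac d{d\tau}\log\frac{a_\nu}{a_{\s O}}=s_\nu-c\,\alpha_\nu-h,\qquad
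c=e^{-r}\mu_1,\qquad h=\beta(r)\mu_2+\tfrac14re^{-r}\mu_1^2,
\end{equation}
where $\beta(r)=\frac1{4r}\int_0^rye^{-y}dy$. The same formula gives the eigenvalues in the directions
$\s I$ and $\s F$. Note that $0\leq h\leq\mu_2/(2e)$.

\emph{Step 3: orbits of the limit system.} Since $c,h\to0$ as $r\to\infty$, $r$ is bounded along forward
orbits. On the edge $\s O\nu$ the right side of \eqref{eq:limit} is $s_\nu-\alpha_\nu^2\Phi(r)$, where
\[
\Phi(r)=\frac{(3+r)e^{-r}}4+\frac{1-e^{-r}}{4r},\qquad \Phi'<0,\quad\Phi(0)=1,\quad\Phi(\infty)=0 .
\]
So for $\nu=\s A,\s B,\s C$ the open edge is attracted to an interior equilibrium $Q_\nu$, while the edge
$\s{OD}$ flows to the vertex $\s D$. We now find saddle-to-sink connections in three triangles.

In the triangle $\s{OAB}$ put $\vartheta=a_{\s B}^2/(a_{\s A}^2+a_{\s B}^2)$ and $c_*=0.04/(m+1)$. Then
$\mu_1=-1+(m+1)\vartheta$, $\mu_2=1+(m^2-1)\vartheta=m+(m-1)\mu_1$, and
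\[
\dot\vartheta=2(m+1)\vartheta(1-\vartheta)(c_*-c),\qquad
\frac{\dot r}{2r}=\Big(1+\frac r4\Big)e^{-r}\mu_1^2+\beta\mu_2-0.96-0.04\,\vartheta .
\]
Fix $r_0>0$ with $\Phi(r_0)>0.96$. At $r=r_0$ and for large $m$,
\[
\dot r/2r\geq\Phi(r_0)-0.96+\vartheta\big(\beta(r_0)(m^2-1)-2m-3\big)>0 .
\]
Where $c=c_*$ and $r\geq r_0$, we have $\mu_2\geq m$ and $r\leq\log(m/c_*)$, so $\beta\mu_2>1$ for large
$m$. There $\dot r>0=\dot\vartheta$, and hence $\dot c<0$. The region $\{r>r_0,\ c<c_*\}$ contains
$Q_{\s A}$, and the flow crosses both of these boundary curves inwards. Inside it $\vartheta$ increases to
$1$, once positive. Thus $Q_{\s B}$ lies in the region and is a sink, and the unstable branch of the saddle
$Q_{\s A}$ tends to it.

In the triangle $\s{OBC}$ we have $\frac d{d\tau}\log(a_{\s C}/a_{\s B})=0.01+c(m-1.4)\geq0.01$. The limit
set of an interior orbit lies in the edge $\s{OC}$. It is not reduced to the vertex $\s C$, where
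$a_{\s O}$ grows. So the unstable branch of $Q_{\s B}$ tends to the sink $Q_{\s C}$.

In the triangle $\s{OCD}$ both clusters satisfy $s=0.38\,\alpha+0.478$, and $h\leq1.96/(2e)<0.37$. Hence
\[
\frac d{d\tau}\Big(\frac1{0.9}\log\frac{a_{\s D}}{a_{\s O}}-\frac1{1.4}\log\frac{a_{\s C}}{a_{\s O}}\Big)
=\Big(\frac1{0.9}-\frac1{1.4}\Big)(0.478-h)>0.04 .
\]
So $Q_{\s C}$ is a saddle here, and the limit set of an interior orbit lies in the edges $\s{OD}$ and
$\s{CD}$. On the latter, $\frac d{d\tau}\log(a_{\s D}/a_{\s C})=0.5\mu_1-0.19>0$. Thus $\s C$ is a source,
both edges flow to the sink $\s D$, and so does the unstable branch of $Q_{\s C}$.

The connections $\s A\to Q_{\s A}\to Q_{\s B}\to Q_{\s C}\to\s D$ and the signs of the eigenvalues persist
under $C^1$ perturbations, hence for small $\delta$ and large $J$. Comparing $\s I$ with $\s A$ and $\s F$
with $\s D$, we see that the direction $\s I$ is stable at $\s A,Q_{\s A},Q_{\s B}$, and that the direction
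$\s F$ is unstable at $Q_{\s C},\s D$.

\emph{Step 4: the three orbits.} Let $S_1=\s{IAOB}$, $S_2=\s{OBC}$, $S_3=\s{OCDF}$, $P_1=Q_{\s B}$ and
$P_2=Q_{\s C}$. If all modes present have one direction, then $G_j=\frac12\sin^2\varphi_j$, where
$\varphi_j$ is its angle with $\omega_j$. So the edges $\s{IA}$ and $\s{DF}$ flow from $\s I$ to $\s A$ and
from $\s D$ to $\s F$. Up to $O(\delta^4)$, the eigenvalues at $\s I$ are $\delta^2(s+\alpha+0.05)$, and
those at $\s F$ are $\delta^2(s-0.9\alpha-0.02)$. Hence $\s I$ is a source in $S_1$ and $\s F$ is a sink in
$S_3$.

If a saddle has a single unstable direction $a_\nu$, whose branch tends to a sink, then all nearby points
with $a_\nu>0$ tend to that sink. Take a point of the edge $\s{IA}$ near $\s I$. Adding a small
$a_{\s O}>0$ makes its orbit tend to $Q_{\s A}$. Adding then a small $a_{\s B}>0$ makes it tend to
$Q_{\s B}$. This is the first orbit. The second was found in Step 3. For the third, we perturb the orbit
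$Q_{\s C}\to\s D$ within the unstable manifold of $Q_{\s C}$, so that $a_{\s F}>0$.

\emph{Step 5: nonsymmetric perturbations.} At a symmetric state the linearisation splits into its
symmetric part and, for each cluster $\nu$, a scalar acting on the perturbations of that cluster with zero
sum. If $a_\nu=0$, this scalar is the eigenvalue in the direction $\nu$ found above. It remains to see that
it is nonzero at $Q_\nu$. Take two modes $i,j$ of the cluster, and let $\gamma_J(w)$ be the mean of
$\kappa_{\omega_\nu}(Y)$ when $z_i+z_j$ is replaced by $w$. By Step 1, $\gamma_J\to\gamma$ with all
derivatives. Expanding the means over discs and circles gives
\[
G_i-G_j=-\tfrac18\big(\Delta\gamma(0)+o(1)\big)(a_i^2-a_j^2)\qquad(J\to\infty).
\]
By the heat equation, $\frac14\Delta\gamma(0)$ is the derivative of the Gaussian mean
$\E\,\kappa_{\omega_\nu}(Y)$ with respect to $a_\nu^2$. It is nonzero for small $\delta$: on the edge
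$\s O\nu$ the limit \eqref{eq:small} equals $\frac14\alpha_\nu^2(2-(2+r)e^{-r})$, whose $r$-derivative is
positive. This proves (ii).

The first and third orbits are transversal, because one starts at a source and the other ends at a sink.
Along the second, the symmetric perturbations and those of $\s B$ are stable at $P_2$, and those of $\s C$
are unstable at $P_1$. This proves (iii).
\end{proof}

\section{Heteroclinic $p$-harmonic functions}\label{sec:hetero}

We now realise the orbits of Proposition \ref{prop:chain} by $p$-harmonic functions which are periodic in
$x$. The periods are chosen so that the given modes are the only resonant ones.

\subsection*{The lattice and the linear problem}

After a small perturbation, $\omega_j=(\xi_{n_j},n_j\theta_0)$, where $\xi_n=(1-n^2\theta_0^2)^{1/2}$ and
$\theta_0>0$ is small and transcendental. We can also arrange that, for each $j$, some prime divides all
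the positive integers $n_i$ except $n_j$. The numbers $\xi_n$, $0\leq n<1/\theta_0$, are linearly
independent over $\mathbb Q$, since the polynomials $1-n^2y^2$ are squarefree and pairwise coprime.

Fix a small $\varkappa>0$. From now on, $o(1)$ denotes a quantity which is uniformly as small as we wish
if first $\varkappa$ and then $|\eps|$ are small enough. In this section, constants do not depend on
$\varkappa$ or $\eps$. By Kronecker's theorem we can choose $L=L(\eps)$ such that, as $\eps\to0$ from
either side, $L|\eps|\to\varkappa$ and, modulo $1$,
\[
L\xi_{n_j}\to n_j\sqrt2+\frac{\varkappa\sigma_j\,\mathrm{sgn}\,\eps}{2\xi_{n_j}},\qquad
L\xi_n\to\frac12\quad\mbox{for the other }n\in[0,1/\theta_0).
\]
The lattice $\Lambda=\{((l+n\sqrt2)/L,\,n\theta_0):l,n\in\mathbb Z\}$ then contains vectors
$k_j\to\omega_j$ with
\begin{equation}\label{eq:detune}
|k_j|=1-\tfrac\eps2\big(\sigma_j+o(1)\big).
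\end{equation}
Finitely many of its horizontal lines meet the unit circle, all transversally. Their lattice points other
than the $\pm k_j$ are at distance at least $1/(CL)$ from the intersections. So, with
$d_k=\min\{1,||k|-1|\}$,
\begin{equation}\label{eq:count}
\#\big\{k\in\Lambda\setminus\{\pm k_j\}_j:\ d_k<d\big\}\leq CLd\qquad(0<d\leq1).
\end{equation}
No fixed nontrivial integer combination of the $k_j$ vanishes for small $\eps$. Hence the phases
$(k_j\cdot x)_j$ become equidistributed as $\eps\to0$, when $x$ ranges over a period cell.

Let $\cP_S$ be the class of functions, even in $x$, whose frequencies lie in the group generated by the
$k_j$, $j\in S$. This group contains no other $k_i$, by the choice of the $n_j$. Fix a radial
$\psi\in C^\infty_c(B_1)$ on $\R^3$ with integral one, and let $[g]_j(t)$ be the coefficient of
$\cos(k_j\cdot x)$ in $\psi*g$. The \emph{amplitudes} $A_j=\frac12([u]_j-[u]_j'/|k_j|)$ of $u$ satisfy
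\begin{equation}\label{eq:A}
A_j'=-|k_j|A_j-\frac{[\Delta u]_j}{2|k_j|}.
\end{equation}
The harmonic function $\cE^sa=\sum a_je^{-|k_j|(t-s)}\cos(k_j\cdot x)$ has amplitudes $a$ at $t=s$. A
\emph{weight} is a function $\rho(t)>0$ with $|\rho'/\rho+1|\leq C|\eps|$.

\begin{lemma}[The linear problem]\label{lem:linear}
Let $(E,E^+)$ be $(L^4,W^{2,4})$ or $(W^{-1,3/2},W^{1,3/2})$. Let $\rho$ be a weight, and let $g\in\cP_S$
satisfy $\|g\|_{E(B_1(x,t))}\leq\rho(t)$ for all $(x,t)$. There are solutions $\cR^sg\in\cP_S$, $s\in\R$, of
$\Delta u=g$, linear in $g$, with zero amplitudes at $t=s$ and
\[
\|\cR^sg\|_{E^+(B_9(x,s))}\leq CL\rho(s).
\]
Any two of them differ by some $\cE^sa$. Every solution $u=O(\rho)$ in $\cP_S$ equals $\cE^sA(s)+\cR^sg$.
\end{lemma}

\begin{proof}
We have $u=\Gamma*g+\psi*u$, where $\Gamma$ is compactly supported and $\Delta\Gamma=\delta_0-\psi$. The
first term is controlled by the Calder\'on--Zygmund estimates. The Fourier coefficients of the second
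solve $u_k''-|k|^2u_k=g_k$, where $\sum(1+|k|)^M|g_k|^2\leq C_M\rho^2$ for all $M$. If $k$ is not one of the
$\pm k_j$, then $|\eps|=o(1)d_k$. So there is exactly one solution of size $O(\rho)$, and variation of
constants gives
\[
|u_k(t)|\leq C\rho(t)\int_\R e^{-d_k|y|/2}\,\frac{|g_k(t+y)|}{\rho(t+y)}\,dy .
\]
By \eqref{eq:count} and the Cauchy--Schwarz inequality, the sum over these $k$ with $|k|<2$ is at most
$C\rho\int(e^{|y|/CL}-1)^{-1/2}dy\leq CL\rho$. The sum of $|k|^2|u_k|$ over $|k|\geq2$ is at most
$C\sqrt L\rho$. Finally $[u]_j=A_j+A_j^+$, where $(A_j^+)'=|k_j|A_j^++[g]_j/(2|k_j|)$. This equation has
exactly one solution of size $O(\rho)$, and it is at most $C\rho$. We define $\cR^sg$ by these choices and
by solving \eqref{eq:A} with $A(s)=0$. Derivatives in $t$ are estimated from the equations.
\end{proof}

\subsection*{Existence}

We call a $p$-harmonic function $u\in\cP_S$ on $\R^3$ \emph{slow} if $\rho:=|A|>0$ and
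\[
\|u-\cE^sA(s)\|_{W^{2,4}(B_8(x,s))}=o(1)\rho(s)\qquad\mbox{for all }(x,s).
\]
Its \emph{profile} is $a=A/\rho$. By \eqref{eq:A},
\begin{equation}\label{eq:Xu}
A'=-A+\frac\eps2\rho X^u,\qquad X^u_j=\frac{2(1-|k_j|)}\eps a_j+\frac{[\cN(u)]_j}{|k_j|\rho}=X_j(a)+o(1).
\end{equation}
To see the last equality, note that near $(x,s)$ the function $u/\rho(s)$ is $W^{2,4}$-close, hence
$C^1$-close, to a translate of $H_{a,\theta}$ with $\theta_j=k_j\cdot x$. The $H_{a,\theta}$ with $|a|=1$,
together with their rotations, form a compact family $\mathcal H$ of nonconstant harmonic functions. Their
gradients are small only on sets of small measure, so $\cN(u)/\rho(s)$ is $L^1$-close to
$\cN(H_{a,\theta})$. Now $\psi*\cN(H_{a,\theta})(0)$ is continuous in $(a,\theta)$. Equidistribution,
\eqref{eq:average} and \eqref{eq:detune} give \eqref{eq:Xu}. In particular $\rho$ is a weight.

\begin{lemma}[Lifting an orbit]\label{lem:lift}
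Let $a^0$ be one of the three orbits, with its face $S$, or the constant orbit $P_0$, with $S=\{\s I\}$.
There is a slow $u\in\cP_S$ with profile $a^0(\eps t/2)+o(1)$.
\end{lemma}

\begin{proof}
Put $\mu(a)=X(a)\cdot a/|a|^2+\log|a|$ and $\tilde X(a)=X(a)-\mu(a)a$ on $\R^S$. This field extends the flow
on the sphere and makes the sphere attracting. By hyperbolicity and transversality, the operator
$\frac d{d\tau}-D\tilde X(a^0)$ has a bounded right inverse $\mathcal T:L^\infty(\R)\to W^{1,\infty}(\R)$,
with exponentially decaying kernel \cite{Pa}.

Let $\mathcal K$ be the set of pairs $(y,g)$ with $\|y\|_{W^{1,\infty}}\leq\delta_1$, $g\in\cP_S$, and
$\|g\|_{L^4}\leq M$ on all unit balls. It is convex, and compact for locally uniform convergence of $y$ and
weak local convergence of $g$. Given $(y,g)$, put $\tau=\eps t/2$ and $a=a^0+y$. Define $\rho$ by
$\rho'/\rho=-1+\frac\eps2\mu(a)$, $\rho(0)=1$, and set
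\[
u=\cE^l\big((\rho a)|_{t=l}\big)-\eps\,\cR^l(\rho g)\qquad\mbox{for }l\leq t<l+1,\quad l\in\mathbb Z .
\]
We assign to $(y,g)$ all pairs $(\tilde y,\tilde g)$ such that $\tilde g$ obeys the same constraints as $g$,
$\rho\tilde g=\cN(u)$ wherever $\nabla u\neq0$, and
\[
\tilde y=\mathcal T\big(\tilde X(a)-\tilde X(a^0)-D\tilde X(a^0)y+X^u-X(a)\big).
\]
Here $X^u$ is as in \eqref{eq:Xu}, with $\rho\tilde g$ in place of $\cN(u)$.

By Lemma \ref{lem:linear}, the second term in $u$ has relative size $O(\varkappa)$ in $W^{2,4}$. So the set
of such pairs is nonempty for a fixed large $M$, and it is convex. The proof of \eqref{eq:Xu} gives
$X^u-X(a)=o(1)$. Hence the set lies in $\mathcal K$, for any fixed small $\delta_1$. The graph of this
correspondence is closed, because weak convergence in $W^{2,4}$ implies convergence in $C^1$, and $\cN(u)$
is linear in $D^2u$. The Kakutani--Fan--Glicksberg theorem gives a fixed point.

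At a fixed point $A=\rho a$ solves \eqref{eq:A} with $\Delta u=-\eps\rho g$. So the formulas for different
$l$ define one function $u\in W^{2,4}_\loc$, and $\Delta u=-\eps\cN(u)$ on $\{\nabla u\neq0\}$. A $C^1$
function which is $p$-harmonic away from its critical set is $p$-harmonic \cite{JLM}.
\end{proof}

\subsection*{Exponential matching}

Our solutions may have critical points, so we must control the degeneracy of the linearised equation. For
two functions $u,\tilde u$ let $\mathbf a$ be the mean of the derivative of $\xi\mapsto|\xi|^\eps\xi$ over
the segment from $\nabla u$ to $\nabla\tilde u$, and let $\mathbf b=(\mathbf a-\mathrm{Id})/\eps$. Thus
$\Delta_pu-\Delta_p\tilde u=\div(\mathbf a\nabla(u-\tilde u))$.

\begin{lemma}[The linearised equation]\label{lem:weight}
Let $|\eps|$ be small, and let $u\in W^{2,4}(B_8)$ be $p$-harmonic and sufficiently close to a member of
$\mathcal H$. Then $\int_{B_4}|\nabla u|^{-\gamma_0}\leq C$ for a fixed $\gamma_0>0$. If also
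$\|\nabla\tilde u\|_{L^p(B_4)}\leq C$, then $\mathbf a,\mathbf a^{-1},\mathbf b$ are bounded in
$L^{20}(B_4)$, and nonnegative subsolutions of $\div(\mathbf a\nabla w)=0$ satisfy
\begin{equation}\label{eq:trud}
\sup_{B_R}w\leq C\|w\|_{L^2(B_{R+1})}\qquad(R\leq3).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q(R)=\|\nabla u\|_{L^2(B_{2R}(z))}/\|\nabla u\|_{L^2(B_R(z))}$. For a nonconstant harmonic function,
$Q$ is strictly increasing unless it is a constant $2^{l+3/2}$, $l\in\mathbb Z$. Fix $Q_0$, not of this form,
exceeding $2Q(1)$ for all members of $\mathcal H$ and all $z\in B_5$. The inequality
$|\Delta u|\leq|\eps||D^2u|$ gives uniform interior $W^{2,4}$ estimates. By scaling and compactness,
$Q(R)\leq Q_0$ therefore implies $Q(R/2)\leq Q_0$ when $|\eps|$ is small. So $|\nabla u|^2$ is doubling,
and its supremum on each small ball is at most $C$ times its mean. Such a weight belongs to a Muckenhoupt
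class \cite{CF}, which gives the first assertion.

For any fixed small $\gamma>0$, the three matrices are bounded by
$C|\nabla u|^{-\gamma}+C(|\nabla u|+|\nabla\tilde u|)^\gamma$ when $|\eps|$ is small. This gives the $L^{20}$
bounds. Estimate \eqref{eq:trud} is Trudinger's local maximum principle \cite{Tr}, which in $\R^3$ requires
only $\mathbf a,\mathbf a^{-1}\in L^s$ with $s>3$.
\end{proof}

\begin{lemma}[Matching near an equilibrium]\label{lem:match}
Let $u,\tilde u\in\cP_S$ be slow, with profiles $a,\tilde a=P+o(1)$ on an interval $I$, where $P$ is one of
the $P_i$ and is hyperbolic in $S$. Then $w^s=u/\rho(s)-\tilde u/\tilde\rho(s)$ satisfies, for a fixed
$\gamma>0$,
\[
d(s):=\sup_x\|w^s\|_{L^2(B_8(x,s))}\leq Ce^{-\gamma|\eps|\operatorname{dist}(s,\R\setminus I)} .
\]
\end{lemma}

\begin{proof}
The function $d$ is bounded and $|a-\tilde a|\leq Cd$. Put $D(s)=\sup_td(t)e^{-\gamma|\eps||t-s|}$, with
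$\gamma\leq1$. We have $\Delta w^s=-\eps\div(\mathbf b\nabla w^s)$. By Lemma \ref{lem:weight} and the
inequalities of Caccioppoli and H\"older,
\[
\|\mathbf b\nabla w^s\|_{L^{3/2}(B_2(x,s))}\leq Cd(s).
\]
Hence $|X^u-X^{\tilde u}|\leq Cd$ and $|(\log(\rho/\tilde\rho))'|\leq C|\eps|d$. Writing
\[
w^s=\frac{\rho(t)}{\rho(s)}w^t+\Big(\frac{\rho(t)}{\rho(s)}-\frac{\tilde\rho(t)}{\tilde\rho(s)}\Big)\frac{\tilde u}{\tilde\rho(t)},
\]
we obtain $\|\Delta w^s\|_{W^{-1,3/2}(B_1(x,t))}\leq C|\eps|D(s)e^{s-t+C|\eps||t-s|}$. By
Lemma \ref{lem:linear},
\begin{equation}\label{eq:diff}
\big\|w^s-\cE^s(a-\tilde a)(s)\big\|_{W^{1,3/2}(B_8(x,s))}=o(1)D(s).
\end{equation}
In particular $d\leq C|a-\tilde a|+o(1)D$.

For $s\in I$, the matrix $\mathbf b$ is locally $o(1)$-close in measure, hence in $L^3$, to the derivative
of $\xi\mapsto\xi\log|\xi|$ at $\nabla H_{P,\theta}$. For harmonic $H$ we have
$\cN(H)=\div(\nabla H\log|\nabla H|)$. So \eqref{eq:diff}, equidistribution and the $a$-derivative of
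\eqref{eq:average} give $X^u-X^{\tilde u}=DX(P)(a-\tilde a)+o(1)D$. Since
$a'=\frac\eps2(X^u-(X^u\cdot a)a)$, it follows that
\[
(a-\tilde a)'=\tfrac\eps2\big(D\tilde X(P)(a-\tilde a)+o(1)D\big)\qquad\mbox{on }I .
\]
Let $4\gamma$ be less than the distance from the spectrum of $D\tilde X(P)$ to the imaginary axis. We
integrate the stable part forwards and the unstable part backwards, and find
$d(s)\leq Ce^{-\gamma|\eps|\operatorname{dist}(s,\R\setminus I)}+o(1)D(s)$. This is trivial outside $I$. The
same bound then holds for $D(s)$, and the last term can be absorbed.
\end{proof}

\section{Failure of unique continuation in higher dimensions}\label{sec:glue}

\begin{proof}[Proof of Theorem \ref{thm:space}]
By adding dummy variables we may assume $N=3$. Fix $\varkappa$, and then any $\eps\neq0$, small enough
for Section \ref{sec:hetero}. Constants may now depend on $\eps$.

\emph{The cascade.} Let $u_1,u_2,u_3$ and $W$ be the lifts of the three orbits and of $P_0$. Let
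$\lambda_*=|k_{\s F}|/|k_{\s I}|$ and $\cS u(x,t)=u(\lambda_*Ox,\lambda_*t)$, where $O$ is the rotation with
$\lambda_*O^Tk_{\s I}=k_{\s F}$. Then $\cS W\in\cP_{\{\s F\}}$ is slow, with profile $P_3$. By
\eqref{eq:detune} and Proposition \ref{prop:chain}(i), $\lambda_*-1$ has the sign of $\eps$. Define a
sequence of $p$-harmonic functions by
\begin{align*}
(v_0,v_1,v_2,v_3)&=(W,u_1,u_2,u_3),& v_{i+4}&=\cS v_i&&\mbox{if }\eps>0,\\
(v_0,v_1,v_2,v_3)&=(\cS W,u_3,u_2,u_1),& v_{i+4}&=\cS^{-1}v_i&&\mbox{if }\eps<0 .
\end{align*}
In both cases the frequency $\lambda_i=\max\{\lambda_*,\lambda_*^{-1}\}^{\lfloor i/4\rfloor}$ of $v_i$ grows
geometrically. Up to a power of $\cS$, the functions $v_i$ and $v_{i+1}$ are slow, and their profiles are
near the same equilibrium for large positive and large negative times, respectively.

Let $T_i=T_0\lambda_i^{1/2}$ with $T_0$ large. Translate the functions in $t$ so that the time
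$2T_i/\lambda_i$ of $v_i$ coincides with the time $-2T_i/\lambda_i$ of $v_{i+1}$, and call this time $t_i$.
By Lemma \ref{lem:match} and \eqref{eq:trud}, after multiplication by positive constants, $v_i$ and
$v_{i+1}$ agree for $|t-t_i|\leq20/\lambda_i$ up to a relative error $Ce^{-\gamma|\eps|T_i}$. Since
$\sum T_i/\lambda_i<\infty$, we may assume $t_i\uparrow0$. Patching with cut-off functions of
$\lambda_i(t-t_i)$, we get a function $U_0$ on $\{t<0\}$, equal to $v_0$ near $t=-\infty$.

Let $\lambda(t)$ and $\rho(t)$ be the local frequency and the local size $|A|$, smoothed on the scale
$1/\lambda$, and let $\ell(t)=\int_{t_0}^t\lambda$. Since $\ell(t_i)$ is comparable to $T_i$ for $i\geq1$,
the relative errors are at most
\[
\eta=\eta_0e^{-\gamma_1|\ell|},
\]
where $\gamma_1\in(0,1)$ is fixed and $\eta_0\to0$ as $T_0\to\infty$. As $t\uparrow0$ we have
$\ell\to\infty$, $\lambda\leq C\ell^2$ and $e^{-2\ell}\leq\rho\leq e^{-\ell/2}$.

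Near any point we use \emph{local units}, dividing functions by the value of $\rho$ there and multiplying
lengths by that of $\lambda$. In these units $U_0$ is bounded in $C^{1,\alpha}$, and it is within $C\eta$
of a $p$-harmonic function $v$ to which Lemma \ref{lem:weight} applies. By that lemma and the
$C^{1,\alpha}$ bound, the set where $|v|$ or $|\nabla v|$ is small has small measure. So, given $\nu>0$ and
for small $\eta_0$, there is a smooth $\chi$ on $\{t<0\}$, $0\leq\chi\leq1$, with the following properties in
local units. Each of its derivatives is bounded; $\chi=1$ outside a set of measure $\nu$ in each ball
$B_2$; and $|v|,|\nabla v|\geq c_\nu>0$ on its support.

\emph{Correction to an exact solution.} For a ball $G\subset\subset\{t<0\}$, let $u$ minimise
\[
\int_G\frac1p|\nabla u|^p+\frac K2\chi\lambda^p\rho^{p-2}(u-U_0)^2
\]
subject to $u-U_0\in W^{1,p}_0(G)$ and $|u-U_0|\leq\rho$. Put $u=U_0$ outside $G$. In local units let
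$w=(\pm(u-v)-C\eta)_+$, with $\eta$ frozen at the centre and $C$ so large that
$w\leq(\pm(u-U_0))_+$. Variations which move $u$ towards $U_0$ are admissible. Hence
\[
-\div(\mathbf a\nabla w)+cK\chi w\leq0 ,
\]
where $c>0$ and $\mathbf a$ belongs to the pair $v,\,v\pm w$. As $w$ is bounded, Caccioppoli's inequality
bounds $\nabla w$ in $L^p(B_4)$ independently of $K$, so Lemma \ref{lem:weight} applies. Testing with
$\zeta^2w$, for a cut-off $\zeta$, gives $K\int_{B_2}\chi w^2\leq C\sup_{B_3}w^2$. By \eqref{eq:trud},
\[
\sup_{B_1}w\leq C(\nu+K^{-1})^{1/2}\sup_{B_3}w .
\]
The finite number $M=\sup|u-U_0|/(\eta\rho)$ thus satisfies $M\leq C+C(\nu+K^{-1})^{1/2}M$. Fixing $\nu$
small and $K$ large, we get $|u-U_0|\leq C\eta\rho$. For small $\eta_0$ the constraint is therefore inactive.
We let $G$ exhaust the half-space and use the interior $C^{1,\alpha}$ estimates. This gives a solution of
\[
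-\Delta_pu=K\chi\lambda^p\rho^{p-2}(U_0-u)\quad\mbox{in }\{t<0\},\qquad |u-U_0|\leq C\eta\rho .
\]

\emph{The potential.} For small $\eta_0$ we have $|u|,|\nabla u|\geq c_\nu/2$ in local units near the
support of $\chi$. In particular $u\not\equiv0$. By Schauder's estimates, all derivatives of $u$ and $U_0$
are bounded there, and by interpolation those of $u-U_0$ are $O(\eta^{1/2})$. Hence
\[
V=K\chi\lambda^p\rho^{p-2}\,\frac{U_0-u}{|u|^{p-2}u},
\]
taken to be zero where $\chi=0$, is smooth and satisfies $|D^lV|\leq C_l\lambda^{p+l}\eta^{1/2}$. These
bounds tend to zero as $t\uparrow0$ and as $t\to-\infty$. Since $|u|\geq c\rho$ on the support of $V$, they
also give $|V|\leq C|u|^{\gamma_1/8}$. Finally, the local $C^{1,\alpha}$ norm of $u$ is
$O(\lambda^2\rho)$, which tends to zero as $t\uparrow0$. The extensions of $u$ and $V$ by zero have all the
required properties.
\end{proof}

\end{document}
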